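\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\node}{\mathfrak{n}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title[Endpoint multilinear restriction below H\"older regularity]{The endpoint multilinear restriction estimate below H\"older regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

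\begin{abstract}
The endpoint multilinear restriction estimate conjectured by Bennett-Carbery-Tao is proved without loss, in every dimension, for transversal $C^1$ hypersurfaces whose normals have a logarithmic modulus of continuity. No curvature is assumed. The proof is based on an endpoint Kakeya estimate for rough tubes, which is obtained by solving Monge-Amp\`ere equations scale by scale.
\end{abstract}

\maketitle

\section{Introduction and main results}

Bejenaru and Herr \cite{BH}, building on \cite{BCW,BHT,BB}, proved that the convolution of $L^2$ densities on two submanifolds has an $L^2$ trace on a third one, provided that the three are transversal and of class $C^{1,\beta}$. For surfaces in $\R^3$, Parseval's identity turns this into a bound for the integral of a product of three Fourier transforms. Bennett, Carbery and Tao \cite{BCT} conjectured that the bound survives when the absolute value is placed inside the integral, and that an analogue holds in every dimension. In this paper we prove that statement, under a regularity hypothesis which is weaker than $C^{1,\beta}$ for every $\beta>0$. There are two ingredients, a geometric one and a Fourier analytic one, and each is given its own section.

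\subsection{The endpoint estimate}
Let $2\le m\le n$. We consider sets $\Sigma_1,\dots,\Sigma_m\subset\R^n$ of the following kind.

\begin{assumption}\label{ass}
There are $A,K,\theta>0$ such that
\begin{enumerate}
\item each $\Sigma_j$ is a compact subset of $G_j\graph(h_j)$, where $G_j\in O(n)$ and $h_j$ is a $C^1$ function on an open subset of $\R^{n-1}$ with
\begin{equation}\label{eq:mod}
|\nabla h_j(\xi)-\nabla h_j(\xi')|\le K\big(\log(e+|\xi-\xi'|^{-1})\big)^{-A};
\end{equation}
\item $|\mathfrak n_1\wedge\dots\wedge\mathfrak n_m|\ge\theta$ whenever $\mathfrak n_j$ is a unit normal at a point of $\Sigma_j$.
\end{enumerate}
\end{assumption}

With $\mu_j$ denoting surface measure, we write $\mathcal E_jf(x)=\int_{\Sigma_j}e^{ix\cdot\xi}f(\xi)\,d\mu_j(\xi)$.

\begin{theorem}\label{thm:main}
For every $m$ there is $A=A(m)$ such that, under Assumption \ref{ass},
\begin{equation}\label{eq:main}
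\Big\|\prod_{j=1}^m\mathcal E_jf_j\Big\|_{L^{\frac2{m-1}}(\R^n)}\le C\prod_{j=1}^m\|f_j\|_{L^2(\Sigma_j)},
\end{equation}
where $C$ depends only on $\Sigma_1,\dots,\Sigma_m$. In particular, \eqref{eq:main} holds for transversal compact $C^{1,\beta}$ hypersurfaces, for any $\beta>0$.
\end{theorem}

The case $m=2$ follows from Plancherel's theorem. For $m\ge3$, \eqref{eq:main} was proved in \cite{BCT} on balls of radius $R$ with a loss of $R^\varepsilon$; see also \cite{Bej}. The loss can be reduced to a power of $\log R$ \cite{Ben}. Tao \cite{Tao} removed it for smooth hypersurfaces, $m=n$ and exponents larger than $\frac2{n-1}$, and recorded the endpoint as an open problem. The corresponding endpoint Kakeya estimate is due to Guth \cite{Guth}. Carbery, H\"anninen and Valdimarsson \cite{CHV} showed that it would imply the endpoint restriction estimate in combination with the Mizohata-Takeuchi conjecture, but that conjecture was disproved by Cairo \cite{Cairo}.

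\begin{remark}
For $m=n=3$, Parseval's identity shows that \eqref{eq:main} is equivalent to
\[
\|w(D)(f*g)\|_{L^2(\Sigma_3)}\le C\|w\|_{L^\infty}\|f\|_{L^2(\Sigma_1)}\|g\|_{L^2(\Sigma_2)}
\]
for all bounded Fourier multipliers $w$, the trace being defined by duality. The case $w=1$ is the convolution estimate of \cite{BHT,BH}, which Koch and Steinerberger \cite{KS} extended to Lipschitz surfaces.
\end{remark}

\begin{remark}
We do not reach the full generality of \cite{BH}, where the codimensions are arbitrary. The proof of Lemma \ref{lem:flat} uses that a normal line either lies in a given subspace or meets it trivially, and we have not been able to treat normal spaces of higher dimension. Nor do we decide whether \eqref{eq:main} holds for all $C^1$ hypersurfaces.
\end{remark}

\subsection{Rough tubes}
Put $\Phi_A(t)=t(\log(e+t))^{-A}$. Up to constants, this function is increasing and doubling. We call $\Gamma\subset\Z^n$ a \emph{$(j,c,A,K)$-tube} if there is $\nu\in\R^n$ with $|\nu-e_j|\le c$ such that
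\[
\dist(x-x',\R\nu)\le K\Phi_A(|x-x'|)\qquad\text{for all }x,x'\in\Gamma.
\]
Such a tube has a fixed direction, but it may wander on all scales.

\begin{theorem}\label{thm:kak}
For every $m\geq2$ there are $c_m,A_m>0$ such that, for all $n\ge m$, $K\ge1$ and all finite families $\mathcal T_j$ of $(j,c_m,A_m,K)$-tubes in $\Z^n$,
\[
\sum_{x\in\Z^n}\prod_{j=1}^m\Big(\sum_{\Gamma\in\mathcal T_j}1_\Gamma(x)\Big)^{\frac1{m-1}}\le C(n,K)\prod_{j=1}^m(\#\mathcal T_j)^{\frac1{m-1}}.
\]
\end{theorem}

For straight tubes this is the theorem of \cite{Guth}, while for tubes around Lipschitz curves a version with a small power loss is in \cite{Guth2}. The reason for considering rough tubes is that the Mizohata-Takeuchi inequality is true for them, see Proposition \ref{prop:MT}.

As in \cite{Guth,CV,CHV}, we construct weights whose product dominates a given density and whose sums along tubes are bounded. Ours come from a convex function $\psi$ with bounded gradient and prescribed $\det D^2\psi$: the integral of $\partial_\nu^2\psi$ along a line with direction $\nu$ is bounded, and $\prod_j\partial_{\nu_j}^2\psi\gs\det D^2\psi$ for transversal directions. This is the mechanism behind the transport proof of the isoperimetric inequality and behind Serre's compensated integrability \cite{Serre}.

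Such weights tolerate the wandering of a tube only as long as $D^2\psi$ is not too eccentric. Once it is, either there is a large gain in the pointwise inequality, or the directions lie close to a subspace and we can reduce the dimension. The reduction is a multiscale variant of Knothe's rearrangement, and of the factorization along critical subspaces in \cite{BCCT}. For it to close, the weights have to depend on the density in a stable way.

\section{Construction of the weights}\label{sec:weights}

A \emph{system} in $\Z^m$ consists of a finite set $P$, an ultrametric $d$ on $P$, and random points $X^\sigma\in\Z^m$, $\sigma\in P$, on a common probability space, with
\[
|X^\sigma-X^\tau|\le d(\sigma,\tau).
\]
Let $V_j=\{\nu\in\R^m:|\nu-e_j|\le c_m\}$. A set $\Gamma\subset\Z^m\times P$ is a \emph{$(j,A,K)$-chain} with direction $\nu\in V_j$ if any two distinct elements $(x,\sigma),(x',\sigma')$ of $\Gamma$ satisfy $x\ne x'$ and
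\[
\dist(x-x',\R\nu)+d(\sigma,\sigma')\le K\Phi_A(|x-x'|).
\]

\begin{theorem}\label{thm:weights}
For every $m\ge1$ there are $c_m>0$ and $A_m\ge1$ with the following property. Given $K\ge1$, a system in $\Z^m$ and a finite set $\Lambda\subset\Z^m$, there are $S_1,\dots,S_m:\Lambda\times P\to[0,\infty)$ such that
\begin{enumerate}
\item[(a)] $\prod_jS_j(x,\sigma)\ge\Prob(X^\sigma=x)$ on $\Lambda\times P$;
\item[(b)] $\sum_\Gamma S_j\le C(m,K)$ for every $(j,A_m,K)$-chain $\Gamma\subset\Lambda\times P$.
\end{enumerate}
\end{theorem}

The proof is by induction on $m$. For $m=1$ take $A_1=1$ and $S_1=\Prob(X^\sigma=x)$. If two elements of a chain satisfy $X^\sigma=x$ and $X^{\sigma'}=x'$ for the same outcome, then $|x-x'|\le K\Phi_1(|x-x'|)$, so $|x-x'|\le e^K$. Taking expectations gives (b).

From now on $m\ge2$, and the theorem is assumed in all lower dimensions. In this section, implicit constants depend only on $m$ and $K$. The number $c_m$ is small, and in particular $|\det(\nu_1,\dots,\nu_m)|\ge\frac12$ for $\nu_j\in V_j$. By Hadamard's inequality,
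\begin{equation}\label{eq:had}
\prod_{j=1}^m\nu_j\cdot H\nu_j\gs\det H\qquad\text{for all symmetric }H\ge0\text{ and }\nu_j\in V_j.
\end{equation}

\subsection{Random grids}\label{sub:grid}
Fix integers $a>b\ge2$, depending only on $m$, and put $k_0=8m$. Let $s_k=1$ for $k\le k_0$. For $k>k_0$ let $s_k/s_{k-1}$ be the power of two in $[k^a,2k^a)$. Then
\begin{equation}\label{eq:logs}
k\ls\log s_k\ls k^2\qquad(k\geq 2k_0).
\end{equation}

Let $\Lambda=\Z^m\cap(x_\Lambda+[0,s_N)^m)$ with $x_\Lambda\in\Z^m$. We may assume that $X^\sigma\in\Lambda$. Indeed, the nearest point projection onto $\Lambda$ is $1$-Lipschitz and does not decrease $\Prob(X^\sigma=x)$ for $x\in\Lambda$.

Given a \emph{shift} $\omega\in\{0,\dots,s_N-1\}^m$, the \emph{$k$-cubes} are the sets $x_\Lambda-\omega+s_k(l+[0,1)^m)$ with $l\in\Z^m$. We write $Q_k(x)$ for the one containing $x$. The set $\Lambda$ meets at most $2^m$ of the $N$-cubes, and it lies in a single $k$-cube for $k>N$. We call $x\in\Lambda$ \emph{deep} if
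\[
\dist(x,\R^m\setminus Q_k(x))\ge k^{-b}s_k\qquad\text{for }k_0<k\le N.
\]
Since $a>b$, we have for $k>k_0$
\begin{equation}\label{eq:deep}
x\text{ deep},\quad x'\in\Lambda,\quad|x-x'|\le s_{k-1}\quad\Longrightarrow\quad Q_k(x)=Q_k(x').
\end{equation}
A given $x$ fails to be deep for a proportion at most $4m\sum_{k>k_0}k^{-b}\le\frac12$ of the shifts. If functions $T_j\ge0$ depend on the shift, H\"older's inequality gives $\prod_j\mathbb E_\omega T_j\ge(\mathbb E_\omega\prod_jT_j^{1/m})^m$. It therefore suffices to construct weights at the deep points of a fixed shift, extend them by zero, and average.

For $k>k_0$ write $\sigma\sim_k\tau$ if $d(\sigma,\tau)\le s_{k-1}$, and let $\sim_k$ be equality for $k\le k_0$. These are equivalence relations, which become coarser as $k$ increases.

\begin{lemma}\label{lem:grid}
For each shift there are nested random $k$-cubes $C_k^\sigma\subset C^\sigma_{k+1}$ such that $C_k^\sigma$ depends only on the $\sim_k$ class of $\sigma$, and such that $C_k^\sigma=Q_k(X^\sigma)$ for all $k$ whenever $X^\sigma$ is deep.
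\end{lemma}

\begin{proof}
For $k>N$ take the $k$-cube containing $\Lambda$, and then proceed downwards. Choose a representative $\tau$ in each $\sim_k$ class. For $\sigma$ in this class put $C_k^\sigma=Q_k(X^\tau)$ if this cube lies in $C^\sigma_{k+1}$. Otherwise take the lexicographically first $k$-cube in $C_{k+1}^\sigma$. The last assertion follows from \eqref{eq:deep}.
\end{proof}

\subsection{Directions close to a subspace}
Fix an integer $a'\ge3$ with $a'\ge2A_u$ for all $u<m$, and put $A'=5a'$.

\begin{lemma}\label{lem:flat}
Consider a system in $\Z^m$, the set $\Lambda$ of lattice points in a cube of side $R$, and a subspace $U\subset\R^m$ of dimension $1\le u<m$. Call $\nu$ \emph{flat} if $\dist(\nu,U)\le K(\log(e+R))^{-A'}$. Then there are $F_j:\Lambda\times P\times V_j\to[0,\infty)$ such that
\begin{enumerate}
\item[(a)] $\prod_jF_j(x,\sigma,\nu_j)\ge\Prob(X^\sigma=x)$ if at least $u$ of the vectors $\nu_j$ are flat;
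\item[(b)] $\sum_\Gamma F_j(\cdot,\cdot,\nu)\ls1$ for every $(j,A',K)$-chain $\Gamma\subset\Lambda\times P$ with direction $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $R\ls1$ we take $F_j=1$. So assume that flat vectors lie within $c_m$ of $U$. Let $J$ be the set of those $j$ for which $V_j$ contains a flat vector. Then $\dist(e_j,U)\le2c_m$ for $j\in J$, and hence $\#J\le u$. If $\#J<u$, then (a) is void and we take $F_j=0$. Otherwise $U=\{x:x_{J^c}=Bx_J\}$ for a matrix $B$ with $\|B\|\ls c_m$. The map
\[
x\mapsto(z,y)=(x_J,\ x_{J^c}-\lfloor Bx_J\rfloor)
\]
is a Lipschitz bijection of $\Z^m$ onto $\Z^u\times\Z^{m-u}$. After multiplying $d$ by a constant, it takes our system to another one. In the coordinates $(z,y)$ we use the grids of Section \ref{sub:grid}, with $(a,b)=(a',2)$, on a cube $\Lambda_z\times\Lambda_y$ containing the image of $\Lambda$. Fix a shift, and write $C_k^\sigma=Z_k^\sigma\times Y_k^\sigma$ and $Q_k(z,y)=Q_k(z)\times Q_k(y)$.

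\emph{Step 1: Two systems of lower dimension.} For $(\sigma,y)\in P\times\Lambda_y$, we generate a random point of $\Z^u$ by choosing nested cubes from the top down. The step from a $(k+1)$-cube $q'$ to a $k$-cube $q\subset q'$ has probability
\[
\Prob\big(Z_k^\sigma=q\ \big|\ Z^\sigma_{k+1}=q',\ Y^\sigma_{k-2}=Q_{k-2}(y)\big).
\]
Let $\lambda_{\sigma,y}$ be the law of this point. Similarly, for $(\sigma,z)\in P\times\Lambda_z$, let $\lambda'_{\sigma,z}$ be the law of the point of $\Z^{m-u}$ generated with the probabilities
\[
\Prob\big(Y_k^\sigma=q\ \big|\ Y^\sigma_{k+1}=q',\ Z^\sigma_{k+3}=Q_{k+3}(z)\big).
\]
If a condition has probability zero, we use the uniform distribution. Reveal the cubes in the order $\dots,Z_{k+1}^\sigma,Y^\sigma_{k-2},Z^\sigma_k,Y^\sigma_{k-3},\dots$. The chain rule and Lemma \ref{lem:grid} then give
\begin{equation}\label{eq:chainrule}
\lambda_{\sigma,y}(z)\,\lambda'_{\sigma,z}(y)\ge\Prob(X^\sigma=x)\qquad\text{if $(z,y)$ is deep.}
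\end{equation}

Define
\begin{align*}
(\sigma,y)\approx_k(\sigma',y')&\iff\sigma\sim_{k-2}\sigma'\text{ and }Q_{k-2}(y)=Q_{k-2}(y'),\\
(\sigma,z)\approx_k(\sigma',z')&\iff\sigma\sim_{k}\sigma'\text{ and }Q_{k+3}(z)=Q_{k+3}(z').
\end{align*}
In both constructions, parameters related by $\approx_k$ have the same transition probabilities at all levels $\ge k$. We realize the transitions for all parameters with the same independent uniform random variables, one for each level. Then parameters related by $\approx_k$ produce points in the same $k$-cube. Define the distance of two distinct parameters to be $\sqrt m\,s_k$, where $k\ge k_0$ is minimal such that they are related by $\approx_k$. This is an ultrametric, so we have obtained a system in $\Z^u$ and a system in $\Z^{m-u}$.

\emph{Step 2: Chains project to chains.} Let $\Gamma$ be a $(j,A',K)$-chain of deep points with direction $\nu$. By splitting into residue classes, we divide $\Gamma$ into $O(1)$ parts in which $t=|x-x'|$ exceeds a large constant for any two elements. We consider one part.

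Suppose that $j\in J$ and that $\nu$ is flat. Since $t\ls R$, we have
\[
|z-z'|\sim t,\qquad\dist(z-z',\R\nu_J)+|y-y'|+d(\sigma,\sigma')\le C\Phi_{A'}(t).
\]
Let $i$ be minimal with $s_{i-1}\ge C\Phi_{A'}(t)$. Then $i\ls\log t$ by \eqref{eq:logs}, and $(\sigma,y)\approx_{i+2}(\sigma',y')$ by \eqref{eq:deep}. The distance between these parameters is therefore
\[
\ls s_{i+2}\ls i^{4a'}s_{i-2}\ls\Phi_{a'}(t).
\]
Thus the pairs $(z,(\sigma,y))$ form a $(j,A_u,O(1))$-chain with direction $\nu_J$.

Suppose that $j\notin J$, with $\nu\in V_j$ arbitrary. The vector $\tilde\nu=\nu_{J^c}-B\nu_J$ lies within $O(c_m)\le c_{m-u}$ of $e_j$, and
\[
|y-y'|\sim t,\qquad|z-z'|\le t,\qquad\dist(y-y',\R\tilde\nu)+d(\sigma,\sigma')\ls\Phi_{A'}(t).
\]
Let $i$ be minimal with $s_{i-1}\ge t$, so that $\sqrt{\log t}\ls i\ls\log t$. Then $Q_i(z)=Q_i(z')$ by \eqref{eq:deep}. Moreover $\sigma\sim_{i-3}\sigma'$, because $s_{i-4}\gs\Phi_{3a'}(t)$ and $t$ is large. The distance between $(\sigma,z)$ and $(\sigma',z')$ is therefore
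\[
\ls s_{i-3}\ls i^{-a'}t\ls\Phi_{a'/2}(t).
\]
Thus the pairs $(y,(\sigma,z))$ form a $(j,A_{m-u},O(1))$-chain with direction $\tilde\nu$.

\emph{Step 3.} Let $S_j$, $j\in J$, and $S_j'$, $j\notin J$, be the weights which Theorem \ref{thm:weights} provides for the two systems. At deep points put
\[
F_j=1_{\{\nu\text{ flat}\}}\,S_j(z,(\sigma,y))\quad(j\in J),\qquad F_j=S'_j(y,(\sigma,z))\quad(j\notin J).
\]
If $u$ of the vectors $\nu_j$ are flat, they are those with $j\in J$. Hence (a) follows from \eqref{eq:chainrule}, and (b) follows from Step 2. It remains to average over the shifts and multiply by a constant.
\end{proof}

\subsection{Monge-Amp\`ere potentials}\label{sub:MA}
We now fix an integer $b\ge\max\{8mA',\,2m(2m+2)\}$ and put
\[
a=10mb,\qquad A_m=4a+1,\qquad E_k=k^b,\qquad\eta_k=E_k^{-2}.
\]
We use the grids of Section \ref{sub:grid} with these values of $a$ and $b$. Let $k_1$ be a large constant, depending on $m$ and $K$. By \eqref{eq:logs}, we may assume that
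\begin{equation}\label{eq:narrow}
K\Phi_{A_m}(|x-x'|)\le s_{k-4}\qquad\text{if $k\ge k_1$ and $x,x'$ lie in one $k$-cube.}
\end{equation}
We fix a system, a cube $\Lambda$ of side $s_N$ with $N>k_1$, and a shift.

The following classical facts will be used, for a closed ball $B\subset\R^m$ of radius $r$.
\begin{enumerate}
\item[(F1)] If $g\in C^\infty(B)$ is positive and $\varphi\in C^\infty(\partial B)$, there is a convex $\psi\in C^\infty(B)$ with $\det D^2\psi=g$ in $B$ and $\psi=\varphi$ on $\partial B$ \cite{CNS}.
\item[(F2)] A convex $\psi\in C^2(B)$ satisfies
\[
\min_{\partial B}\psi-Cr\Big(\int_B\det D^2\psi\Big)^{1/m}\le\psi\le\max_{\partial B}\psi.
\]
This is the estimate of Aleksandrov and Bakelman, see \cite[Section 9.1]{GT}.
\item[(F3)] For convex $\psi$ one has $\sup_{\frac12B}|\nabla\psi|\ls r^{-m-1}\int_B|\psi|$, see \cite[Section 6.3]{EG}.
\end{enumerate}

For a $k$-cube $Q$ put $p_\sigma(Q)=\Prob(C_k^\sigma=Q)$, and define
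\[
\mu_\sigma=\sum_{k=k_0}^N\epsilon_k\sum_{Q\ k\text{-cube}}p_\sigma(Q)\,\frac{1_Q}{|Q|}\,dx,\qquad\epsilon_{k_0}=1,\quad\epsilon_k=k^{-2}\ \ (k>k_0).
\]
This measure has mass at most $2$. For a $k$-cube $Q$ with $k_0<k\le N$, the number $\mu_\sigma(Q)$ depends only on the $\sim_k$ class of $\sigma$, and
\begin{equation}\label{eq:mu}
\mu_\sigma(Q)\ge p_\sigma(Q),\qquad\mu_\sigma\ge k^{-2}p_\sigma(Q)|Q|^{-1}\,dx\quad\text{on }Q.
\end{equation}

A \emph{node} of level $k\in[k_1,N]$ is a pair $\node=(Q,\mathcal C)$, where $Q$ is a $k$-cube and $\mathcal C$ is a $\sim_{k-3}$ class. Its \emph{children} are the nodes $(Q',\mathcal C')$ of level $k-1$ with $Q'\subset Q$ and $\mathcal C'\subset\mathcal C$. Let $B_Q$ be the closed ball of radius $2ms_k$ concentric with $Q$. Fix a smooth probability density supported in $(0,1)^m$, and let $\varphi_q$ be its rescaling to the cube $q$. We put
\[
g_\node=\sum_{q\subset Q}\mu_\sigma(q)\varphi_q,\qquad\sigma\in\mathcal C,
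\]
where the sum is over $(k-3)$-cubes. This does not depend on the choice of $\sigma$.

Some nodes will be called \emph{active}. An active node carries a number $\Omega_\node>0$ and a function $\psi_\node\in C^\infty(B_Q)$ with $D^2\psi_\node>0$, such that
\begin{equation}\label{eq:active}
\det D^2\psi_\node\ge g_\node\ \text{ on }B_Q,\qquad\sup_{x,x'\in2Q}|\nabla\psi_\node(x)-\nabla\psi_\node(x')|\ls\Omega_\node.
\end{equation}
The implicit constant does not depend on the level.

All nodes of level $N$ whose cube meets $\Lambda$ are active. For them we put $\Omega_\node=1$ and solve $\det D^2\psi_\node=g_\node+s_N^{-m}$ with zero boundary values. Then \eqref{eq:active} follows from (F1)--(F3).

Let $\node=(Q,\mathcal C)$ be an active node of level $k$, and let $\sigma\in\mathcal C$. For $(k-1)$-cubes $Q'\subset Q$ and $(k-3)$-cubes $q\subset Q$ define
\[
H(Q')=s_{k-1}^{1-m}\int_{2B_{Q'}}D^2\psi_\node\,dx,\qquad H(q)=s_{k-3}^{1-m}\int_qD^2\psi_\node\,dx.
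\]
The function $\det^{1/m}$ is concave and homogeneous on positive matrices, and $\int\varphi_q^{1/m}\sim|q|^{1-1/m}$. Thus \eqref{eq:mu} and \eqref{eq:active} yield
\begin{equation}\label{eq:detH}
\det H(q)\gs p_\sigma(q),\qquad\det H(Q')\gs k^{-2}p_\sigma(Q').
\end{equation}
Since $D^2\psi_\node\ge0$, the $L^1$ norm of $D^2\psi_\node$ on $2B_{Q'}$ is $\ls s_{k-1}^{m-1}\|H(Q')\|$. We apply Poincar\'e's inequality twice, and then (F3) to $\psi_\node$ minus an affine function. This gives
\begin{equation}\label{eq:osc}
\sup_{x,x'\in B_{Q'}}|\nabla\psi_\node(x)-\nabla\psi_\node(x')|\ls\|H(Q')\|.
\end{equation}

We call $Q'$ \emph{round} if $k>k_1$ and all eigenvalues of $H(Q')$ are at least $\|H(Q')\|/E_k$. Otherwise $Q'$ is \emph{terminal}. The active children of $\node$ are those whose cube is round. Their potentials are provided by the next lemma.

\begin{lemma}\label{lem:refine}
Let $\node'=(Q',\mathcal C')$ be a child of $\node$, and put $\Omega_{\node'}=\|H(Q')\|$. There is $\psi_{\node'}$ satisfying \eqref{eq:active} and
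\begin{equation}\label{eq:close}
\big|\psi_{\node'}-\psi_\node-\tfrac12\eta_k\Omega_{\node'}s_{k-1}^{-1}|x-x_{Q'}|^2\big|\ls E_k^{-4}\Omega_{\node'}s_{k-1}\qquad\text{on }Q',
\end{equation}
where $x_{Q'}$ is the center of $Q'$.
\end{lemma}

\begin{proof}
We translate and rescale $x$, multiply $\psi_\node$ by a constant and subtract an affine function. In this way we may assume that $Q'$ is the unit cube centered at $0$ and that $\Omega_{\node'}=1$. By \eqref{eq:osc} we may also assume $|\psi_\node|+|\nabla\psi_\node|\ls1$ on $B=B_{Q'}$. The densities $g_\node$ and $g_{\node'}$ are rescaled accordingly.

Put $\psi_0=\psi_\node+\frac12\eta_k|x|^2$, and use (F1) to solve
\[
\det D^2\psi_1=\det D^2\psi_0-1_{Q'}g_\node+g_{\node'}\ \text{ in }B,\qquad\psi_1=\psi_0\ \text{ on }\partial B.
\]
The right hand side is smooth and at least $g_{\node'}+\eta_k^m$. The functions $g_\node$ and $g_{\node'}$ have the same integral over every $(k-3)$-cube in $Q'$, because $\mathcal C'\subset\mathcal C$. Therefore
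\[
\int g_{\node'}\le\int_B\det D^2\psi_1=\int_B\det D^2\psi_0=|\nabla\psi_0(B)|\ls1.
\]
By (F2) and (F3) we get $|\psi_1|+|\nabla\psi_1|\ls1$ on $2Q'$. So $\psi_{\node'}=\psi_1$ satisfies \eqref{eq:active}.

The difference $\phi=\psi_1-\psi_0$ vanishes on $\partial B$. Since the cofactor matrix of a Hessian is divergence free,
\[
\Div(\mathcal A\nabla\phi)=g_{\node'}-1_{Q'}g_\node,\qquad\mathcal A=\int_0^1\cof\big((1-t)D^2\psi_0+tD^2\psi_1\big)\,dt\gs\eta_k^{m-1}I.
\]
We test this equation with $\phi$. The right hand side has mass $O(1)$ and mean zero on cubes of side $s_{k-3}/s_{k-1}\ls E_k^{-20m}$. Moreover $|\nabla\phi|\ls1$ on $2Q'$. It follows that
\[
\int_B|\phi|^2\ls\int_B|\nabla\phi|^2\ls\eta_k^{1-m}E_k^{-20m}\le E_k^{-18m}.
\]
The Lipschitz bound also gives $\sup_{Q'}|\phi|^{m+2}\ls\int_B|\phi|^2$, which proves \eqref{eq:close}.
\end{proof}

For each $k$-cube $Q$ choose a smooth cutoff $0\le\chi_Q\le1$, supported in the interior of $Q$. We require that $\chi_Q=1$ at distance $\ge s_k/(2E_k)$ from $\R^m\setminus Q$, and that $|D^i\chi_Q|\ls(E_k/s_k)^i$ for $i\le3$. For a line $L=x+\R\nu$ with $\nu\in V_j$ put
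\[
I(\psi,Q,L)=\int_\R(\chi_Q\,\partial_\nu^2\psi)(x+t\nu)\,dt=\int_\R(\psi\,\partial^2_\nu\chi_Q)(x+t\nu)\,dt.
\]
Suppose that $\nabla\psi$ has oscillation $O(\Omega)$ on $Q$. We subtract an affine function from $\psi$ and differentiate the last expression in $x$, to obtain
\begin{equation}\label{eq:shift}
|I(\psi,Q,L+v)-I(\psi,Q,L)|\ls\Omega E_k^3\,|v|/s_k\qquad(v\in\R^m).
\end{equation}
Finally, the \emph{budget} of a line $L$ in an active node $\node$ of level $k$ is
\[
\beta_\node(L)=I(\psi_\node,Q,L)+\eta_k\Omega_\node.
\]
At level $N$ we have $\beta_\node(L)\ls1$, since $\psi_\node$ is convex with bounded gradient on $Q$.

\subsection{Proof of Theorem \ref{thm:weights}}
Let $D_k$ be the smallest constant which works in (b) for all systems and all cubes $\Lambda$ of side $s_k$. The choice $S_j=1$ shows that $D_k\le s_k^m$. We will prove that
\begin{equation}\label{eq:gronwall}
D_N\ls1+\sum_{k=k_1}^Nk^{-2}D_{k-1}\qquad(N>k_1).
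\end{equation}
The discrete Gronwall inequality then gives $\sup_ND_N\ls1$, which is the theorem.

\emph{Step 1: Definition of the weights.} Let $x\in\Lambda$ be deep and $\sigma\in P$. We follow the nodes containing $(x,\sigma)$ downwards from level $N$. There is exactly one active node $\node=(Q,\mathcal C)$ among them, of level $k$ say, for which $Q'=Q_{k-1}(x)$ is terminal. Let $q=Q_{k-3}(x)$. We define
\begin{equation}\label{eq:T}
T_j(x,\sigma,\nu)=\big(\nu\cdot H(q)\nu\big)F_j(x,\sigma,\nu)+k^{-2}\big(\nu\cdot H(Q')\nu\big)G_j(x,\sigma),
\end{equation}
with $F_j$ and $G_j$ as follows. If $k=k_1$, then $F_j=1$ and $G_j=0$.

If $k>k_1$, let $\lambda_1\le\dots\le\lambda_m$ be the eigenvalues of $H(Q')$, and put $\gamma=E_k^{1/(2m)}$. As $Q'$ is not round, we can choose $u<m$ with $\lambda_{u+1}\ge\gamma^2\lambda_u$. Let $U$ be the span of the first $u$ eigenvectors. The events $\{C^\sigma_{k-3}=q\}$ and $\{C^\sigma_{k-1}=Q'\}$ are the same for all $\sigma\in\mathcal C$. Conditioning on either of them therefore turns $(X^\sigma)_{\sigma\in\mathcal C}$ into a new system.
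\begin{itemize}
\item The $F_j$ are the weights of Lemma \ref{lem:flat} for the first of these systems, the cube $q$ and the subspace $U$. By \eqref{eq:logs} we have $\gamma^{-1/2}\le k^{-2A'}\ls(\log(e+s_{k-3}))^{-A'}$. We apply the lemma with a constant, at least $K$, for which all vectors within $\gamma^{-1/2}$ of $U$ are flat.
\item The $G_j$ are weights for the second system on the cube $Q'$, satisfying (a), and (b) with the constant $D_{k-1}$.
\end{itemize}
If one of the events has probability zero, the corresponding weights are set to zero.

\emph{Step 2: The pointwise bound.} We claim that
\begin{equation}\label{eq:lower}
\prod_{j=1}^mT_j(x,\sigma,\nu_j)\gs\Prob(X^\sigma=x)\qquad\text{for all }\nu_j\in V_j.
\end{equation}
Since $x$ is deep, the event $\{X^\sigma=x\}$ is contained in both of the events above. Suppose that $k=k_1$, or that at least $u$ of the $\nu_j$ lie within $\gamma^{-1/2}$ of $U$. Then we use the first terms in \eqref{eq:T}. By \eqref{eq:had} and \eqref{eq:detH}, their product is
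\[
\gs p_\sigma(q)\,\Prob(X^\sigma=x\mid C^\sigma_{k-3}=q)=\Prob(X^\sigma=x).
\]

In the remaining case write $H=H(Q')$, and let $\tilde H$ arise from $H$ by multiplying $\lambda_1,\dots,\lambda_u$ by $\gamma$. We always have $\nu\cdot\tilde H\nu\le\gamma\,\nu\cdot H\nu$. If $\dist(\nu,U)>\gamma^{-1/2}$, then $\nu\cdot H\nu\ge\lambda_{u+1}/\gamma\ge\gamma\lambda_u$, and so $\nu\cdot\tilde H\nu\ls\nu\cdot H\nu$. Hence \eqref{eq:had} implies
\[
\gamma^u\det H=\det\tilde H\ls\gamma^{u-1}\prod_j\nu_j\cdot H\nu_j.
\]
By \eqref{eq:detH}, the product of the second terms in \eqref{eq:T} is therefore
\[
\gs k^{-2m-2}\gamma\,p_\sigma(Q')\,\Prob(X^\sigma=x\mid C^\sigma_{k-1}=Q').
\]
Since $\gamma\ge k^{2m+2}$, this proves \eqref{eq:lower}.

\emph{Step 3: Sums along chains.} Let $M_k$ be the supremum of
\[
\beta_\node(L)^{-1}\sum_\Gamma T_j(\cdot,\cdot,\nu).
\]
Here $\node=(Q,\mathcal C)$ ranges over the active nodes of level $k$, $\Gamma\subset Q\times\mathcal C$ over the $(j,A_m,K)$-chains of deep points, $\nu$ is the direction of $\Gamma$, and $L$ is a line with direction $\nu$ through a point of $\Gamma$. We put $M_{k_1-1}=0$.

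Fix such $\node,\Gamma,L$, and write $\psi=\psi_\node$ and $E=E_k$. By \eqref{eq:narrow}, all points of $\Gamma$ lie within $s_{k-4}$ of $L$, and all their parameters are $\sim_{k-3}$ equivalent. Below, $Q'$ ranges over the $O(k^a)$ cubes of level $k-1$ which contain points of $\Gamma$, and $\Gamma_{Q'}$ is the part of $\Gamma$ in $Q'$.

These points are deep, so the balls $2B_{Q'}$ lie in $\{\chi_Q=1\}$. The cutoffs $\chi_{Q'}$ have disjoint supports and $\partial_\nu^2\psi\ge0$. Hence
\begin{equation}\label{eq:sum1}
\sum_{Q'}I(\psi,Q',L)\le\beta_\node(L).
\end{equation}
The balls $2B_{Q'}$ have bounded overlap and lie within $O(s_{k-1})$ of $L$. By Fubini's theorem and \eqref{eq:shift},
\begin{equation}\label{eq:sum2}
\sum_{Q'}\nu\cdot H(Q')\nu\ls\sup_{|v|\ls s_{k-1}}I(\psi,Q,L+v)\ls I(\psi,Q,L)+\Omega_\node E^3k^{-a}\ls\beta_\node(L).
\end{equation}

Suppose that $Q'$ is round. By \eqref{eq:narrow}, $\Gamma_{Q'}$ lies in a single child $\node'$. Let $L'$ be a line with direction $\nu$ through one of its points. From \eqref{eq:close} and $|D^2\chi_{Q'}|\ls(E/s_{k-1})^2$ we get
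\[
I(\psi_{\node'},Q',L')\le I(\psi,Q',L')+CE^{-2}\Omega_{\node'}.
\]
By \eqref{eq:osc} and \eqref{eq:shift}, we may replace $L'$ by $L$ on the right, with an error of the same size. Roundness implies $\Omega_{\node'}\ls E\,\nu\cdot H(Q')\nu$. Therefore
\begin{equation}\label{eq:round}
\sum_{\Gamma_{Q'}}T_j\le M_{k-1}\beta_{\node'}(L')\le M_{k-1}\big(I(\psi,Q',L)+CE^{-1}\nu\cdot H(Q')\nu\big).
\end{equation}

Suppose that $Q'$ is terminal. The $(k-3)$-cubes $q$ which contain points of $\Gamma_{Q'}$ lie in $\{\chi_{Q'}=1\}$, and within $O(s_{k-3})$ of $L$. By Fubini's theorem and \eqref{eq:shift},
\[
\sum_q\nu\cdot H(q)\nu\ls I(\psi,Q',L)+\Omega_\node E^3k^{-2a}.
\]
In each $q$, the sum of $F_j$ over $\Gamma$ is $O(1)$; for $k>k_1$ this uses $A_m\ge A'$. Consequently, with a constant $C_1$,
\begin{equation}\label{eq:terminal}
\sum_{\Gamma_{Q'}}T_j\le C_1I(\psi,Q',L)+C\Omega_\node E^3k^{-2a}+k^{-2}D_{k-1}\,\nu\cdot H(Q')\nu.
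\end{equation}

We add \eqref{eq:round} and \eqref{eq:terminal} over all $Q'$. Using \eqref{eq:sum1}, \eqref{eq:sum2}, $E^{-1}\le k^{-2}$ and $E^3k^{-a}\le k^{-2}\eta_k$, we arrive at
\[
M_k\le(1+Ck^{-2})\max\{M_{k-1},C_1\}+Ck^{-2}D_{k-1}.
\]
Hence $M_N\ls1+\sum_{k=k_1}^Nk^{-2}D_{k-1}$.

\emph{Step 4.} By \eqref{eq:narrow}, a chain in $\Lambda\times P$ meets at most $2^m$ nodes of level $N$, and there all budgets are $O(1)$. So the functions $\inf_{\nu\in V_j}T_j(x,\sigma,\nu)$ have sums $O(M_N)$ along chains of deep points. By \eqref{eq:lower}, their product is $\gs\Prob(X^\sigma=x)$. Averaging over the shifts and multiplying by a constant, we obtain \eqref{eq:gronwall}. \qed

\section{The restriction estimate}\label{sec:restriction}

\subsection{A weighted $L^2$ estimate}
We write $x=(t,y)\in\R\times\R^{n-1}$ and
\[
\mathcal Ef(t,y)=\int e^{i(th(\xi)+y\cdot\xi)}f(\xi)\,d\xi.
\]

\begin{proposition}\label{prop:MT}
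Let $B\ge1$ and $0<c<1$. Suppose that $h\in C^1(\R^{n-1})$ satisfies $|\nabla h|\le c$, and \eqref{eq:mod} with $A=B+10$. There is $K'=K'(n,B,K)$ such that the following holds. If $S:\Z^n\to[0,\infty)$ has finite support, and $\sum_\Gamma S\le1$ for all $(1,c,B,K')$-tubes $\Gamma$, then
\[
\sum_{x\in\Z^n}S(x)\sup_{x+[0,1)^n}|\mathcal Ef|^2\le C(n,B,K)\|f\|_{L^2}^2
\]
for all $f$ supported in the unit ball.
\end{proposition}

\begin{proof}
We use an induction on scales in which each step costs a factor $1+O(k^{-2})$. The windowed Fourier transform in Step 3 is used much as in \cite{Tao}. Implicit constants depend on $n$, $B$ and $K$.

\emph{Step 1: Set-up.} Let $k_0$ be a large constant. For $k\ge k_0$ put
\[
\delta_k=2^{-k}k^{B+6},\qquad L_k=2^kk^4,\qquad\ell_k=2^kk^2,\qquad\lambda_k=2^k\prod_{i\ge k}(1-i^{-2}).
\]
Let $N>k_0$ be so large that $S$ is supported in $|t|\le R-1$, where $R=L_N$. Let $\mathcal U_k(\xi_0)$ be the set of those $u\in L^2(\R^n)$ whose Fourier transform is supported in
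\[
\{(\tau,\xi):|\tau-h(\xi)|\le R^{-1},\ |\xi-\xi_0|\le\delta_k\}.
\]
Put $v(\xi)=-\nabla h(\xi)$. By \eqref{eq:mod},
\begin{equation}\label{eq:vel}
|v(\xi)-v(\xi_0)|\ls k^{-B-10}\qquad\text{if }|\xi-\xi_0|\le2\delta_k.
\end{equation}

Let $\kappa_k=C_0\sum_{i\ge k}i^{-2}$ with a large constant $C_0$. For $|v|\le c$, let $\mathcal G_k(v)$ be the class of all finite unions $\Gamma$ of segments $\{(t,y_I+tv):t\in I\}$ with the following two properties. The $I$ are disjoint open intervals of length $\lambda_k$. Moreover, there is $\nu\in\R^{n-1}$ with $|\nu|\le c$ such that
\begin{equation}\label{eq:env}
|y-y'-(t-t')\nu|\le\kappa_k\Phi_B(|t-t'|)\qquad\text{for all }(t,y),(t',y')\in\Gamma.
\end{equation}
For a bounded, uniformly continuous $W\ge0$ put
\[
\mathcal L_k(W,v)=\sup_{\Gamma\in\mathcal G_k(v)}\int_\Gamma W\,dt.
\]
This quantity dominates the integral of $W$ along every line with direction $(1,v)$. The class $\mathcal G_k(v)$ is translation invariant. Hence convolving $W$ with a positive measure multiplies $\mathcal L_k(W,v)$ by at most the mass of that measure.

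For $k_0\le k\le N$ let $M_k$ be the best constant in
\[
\int|u|^2W\le M_kR^{-1}\mathcal L_k(W,v(\xi_0))\,\|u\|_{L^2}^2,\qquad u\in\mathcal U_k(\xi_0),\quad\xi_0\in\R^{n-1}.
\]
We will show that $M_N\ls1$ and $M_k\le(1+Ck^{-2})M_{k+1}$.

\emph{Step 2: Averaging along the direction of propagation.} Let $u\in\mathcal U_k(\xi_0)$ and $v=v(\xi_0)$. By \eqref{eq:vel}, $\tau+v\cdot\xi$ is constant up to $O(L_k^{-1})$ on the Fourier support of $u$. So for each $y$, the bounded function $F(t)=|u(t,y+tv)|^2$ has spectrum in $[-C/L_k,C/L_k]$.

Let $P_\ell$ be the Poisson kernel on $\R$, and let $\chi\in C_0^\infty(\R)$ equal $1$ on $[-C,C]$. The kernel of the multiplier $\chi(L_k\tau)$ is $O(P_{L_k})$. The function $(1-e^{-k^{-2}|\tau|})\chi(\tau)$ and its second distributional derivative have total mass $O(k^{-2})$. Therefore the kernel of $(1-e^{-\ell_k|\tau|})\chi(L_k\tau)$ is $O(k^{-2}P_{L_k})$. It follows that
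\[
F\ls F*P_{L_k},\qquad F\le F*(P_{\ell_k}+Ck^{-2}P_{L_k}).
\]
For $k=N$, the first inequality and $P_{L_N}\le R^{-1}$ give $M_N\ls1$. For $k<N$, the second one gives
\begin{equation}\label{eq:Wtilde}
\int|u|^2W\le\int|u|^2\tilde W,\qquad\tilde W(x)=\int W(x+t(1,v))\,(P_{\ell_k}+Ck^{-2}P_{L_k})(t)\,dt.
\end{equation}
Since $|(\log P_\ell)'|\le\ell^{-1}$, we have
\begin{equation}\label{eq:slow}
\tilde W(x+t(1,v))\ge e^{-|t|/\ell_k}\tilde W(x),\qquad\mathcal L_k(\tilde W,v)\le(1+Ck^{-2})\mathcal L_k(W,v).
\end{equation}

\emph{Step 3: Passing to smaller caps.} Let $\delta=\delta_{k+1}$. Fix a real, even function $\phi\in C_0^\infty(\R^{n-1})$, supported in the unit ball, with $\|\phi\|_{L^2}=1$. Put
\[
u_\xi=\delta^{-\frac{n-1}2}\phi\big((D_y-\xi)/\delta\big)u.
\]
Then $u_\xi\in\mathcal U_{k+1}(\xi)$, and $u_\xi=0$ unless $|\xi-\xi_0|\le2\delta_k$. By Plancherel's theorem in $\xi$,
\[
\int|u_\xi(t,y)|^2\,d\xi=(|u(t,\cdot)|^2*p)(y),\qquad p(y)=(2\pi\delta)^{n-1}|\check\phi(\delta y)|^2.
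\]
Here $p$ is an even probability density, with mass $O(k^{-2})$ outside the ball of radius $r=k^2/\delta\sim2^kk^{-B-4}$. Define
\[
W^*(t,y)=\sup_{|z|\le r}\tilde W(t,y+z).
\]
Then $\tilde W\le(1+Ck^{-2})\,W^**p$, where the convolution is in $y$. Together with \eqref{eq:Wtilde}, this yields
\[
\int|u|^2W\le(1+Ck^{-2})\iint|u_\xi|^2W^*\,dx\,d\xi.
\]
We have $\int\|u_\xi\|_{L^2}^2\,d\xi=\|u\|_{L^2}^2$. In view of \eqref{eq:slow}, the bound $M_k\le(1+Ck^{-2})M_{k+1}$ thus follows once we show that
\begin{equation}\label{eq:transfer}
\mathcal L_{k+1}(W^*,v')\le(1+Ck^{-2})\mathcal L_k(\tilde W,v)\qquad\text{for }v'=v(\xi),\ |\xi-\xi_0|\le2\delta_k.
\end{equation}

Let $\Gamma'\in\mathcal G_{k+1}(v')$, with associated vector $\nu$. Cut each of its intervals in half, and let $I$ be one of the halves. Consider the compact set of points with $t\in\bar I$ whose distance in $y$ from the corresponding closed segment is at most $r$. Let $x_I$ be a point of this set where $\tilde W$ is maximal. We replace the segment over $I$ by a segment of the line $x_I+\R(1,v)$, taken over the concentric interval of length $(1-k^{-2})|I|=\lambda_k$. Let $\Gamma$ be the union of the new segments. Since $|I|/\ell_k\ls k^{-2}$, \eqref{eq:slow} gives
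\[
\int_{\Gamma'}W^*\,dt\le\sum_I|I|\,\tilde W(x_I)\le(1+Ck^{-2})\int_\Gamma\tilde W\,dt.
\]

It remains to check \eqref{eq:env} for $\Gamma$, with the same $\nu$. For two points on one segment, it follows from \eqref{eq:vel} and
\[
|v'-\nu|\le\kappa_{k+1}(\log(e+\lambda_{k+1}))^{-B}.
\]
For two points on different segments we have $|t-t'|\gs2^kk^{-2}$. Each of the points differs from the point of $\Gamma'$ with the same $t$ by at most
\[
r+|v-v'|\,|I|\ls2^kk^{-B-4}\ls k^{-2}\Phi_B(|t-t'|).
\]
So $\Gamma\in\mathcal G_k(v)$ if $C_0$ is large, and \eqref{eq:transfer} is proved. We conclude that $M_{k_0}\ls1$.

\emph{Step 4: Conclusion.} Splitting $f$ into $O(1)$ pieces, we may assume that it is supported in a ball of radius $\delta_{k_0}$ around some $\xi_0$. Let $\varphi$ be a Schwartz function with $|\varphi|\ge1$ on $[-1,1]$ and spectrum in $[-1,1]$. Then $u=\varphi(t/R)\mathcal Ef$ belongs to $\mathcal U_{k_0}(\xi_0)$, and $\|u\|_{L^2}^2\sim R\|f\|_{L^2}^2$.

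The Fourier support of $u$ has bounded diameter. Hence $\sup_{x+[0,1)^n}|u|^2\ls(|u|^2*w)(x)$ with $w(x)=(1+|x|)^{-n-1}$. The sum in the proposition is therefore
\[
\ls\int|u|^2W,\qquad W=w*\sum_xS(x)1_{x+[0,1)^n}.
\]
Let $\Gamma\in\mathcal G_{k_0}(v(\xi_0))$. By \eqref{eq:env}, the lattice points $x$ whose unit cube meets $\Gamma$ form a $(1,c,B,K')$-tube, for a suitable $K'$. Moreover, $\Gamma$ spends time at most $1$ in each cube. Thus $\mathcal L_{k_0}(W,v(\xi_0))\ls1$, and the claim follows from $M_{k_0}\ls1$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:kak}}
Both theorems rest on the following standard duality argument. We take $c_m$ and $A_m$ from Theorem \ref{thm:weights}.

\begin{lemma}\label{lem:dual}
Let $a_1,\dots,a_m:\Z^n\to[0,\infty)$. Suppose that $\sum_xa_j(x)S(x)\le N_j$ for every finitely supported $S\ge0$ whose sums over $(j,c_m,A_m,K)$-tubes are at most $1$. Then
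\[
\sum_{x\in\Z^n}\prod_{j=1}^ma_j(x)^{\frac1{m-1}}\le C(n,K)\prod_{j=1}^mN_j^{\frac1{m-1}}.
\]
\end{lemma}

\begin{proof}
Put $F=\prod_ja_j^{1/(m-1)}$, and let $\Lambda\subset\Z^n$ be a finite set with $Z=\sum_\Lambda F>0$. Let $X$ be a random point of $\Lambda$ with law $F/Z$, and let $\pi:\Z^n\to\Z^m$ be the projection onto the first $m$ coordinates. We apply Theorem \ref{thm:weights} to the system which consists of the single point $\pi X$, and compose the weights with $\pi$. This gives functions $S_j$ on $\Lambda$ with $\prod_jS_j\ge F/Z$.

By splitting into residue classes, a $(j,c_m,A_m,K)$-tube is divided into $O(1)$ parts. On each part $\pi$ is injective, and the image is a $(j,A_m,O(1))$-chain. So $S_j$ has sums $O(1)$ over tubes. Since $F^m\le Z\prod_ja_jS_j$ on $\Lambda$, H\"older's inequality yields
\[
Z\le Z^{\frac1m}\prod_{j=1}^m\Big(\sum_\Lambda a_jS_j\Big)^{\frac1m}\ls Z^{\frac1m}\prod_{j=1}^mN_j^{\frac1m}.
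\]
The claim follows as $\Lambda$ increases to $\Z^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kak}]
Apply Lemma \ref{lem:dual} with $a_j=\sum_{\Gamma\in\mathcal T_j}1_\Gamma$ and $N_j=\#\mathcal T_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $A(m)=A_m+10$. By compactness and the quasi-triangle inequality, we may replace each $\Sigma_j$ by a small neighborhood of one of its points. By transversality, a linear change of variables makes the normal at this point equal to $e_j$, for $j=1,\dots,m$. After a translation, which does not affect $|\mathcal E_jf_j|$, the $j$th piece is then a graph over a small ball centered at the origin of $e_j^\perp$. The defining function $h_j$ satisfies $h_j(0)=0$, $\nabla h_j(0)=0$, and \eqref{eq:mod} with another constant. If the ball is small enough, multiplication by a cutoff extends $h_j$ to a function on $\R^{n-1}$ which satisfies \eqref{eq:mod} and $|\nabla h_j|\le c_m$.

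Put $a_j(x)=\sup_{x+[0,1)^n}|\mathcal E_jf_j|^2$. We apply Proposition \ref{prop:MT} with $t=x_j$, $B=A_m$ and $c=c_m$. It shows that the hypothesis of Lemma \ref{lem:dual} holds, for a suitable $K$, with $N_j\ls\|f_j\|^2_{L^2(\Sigma_j)}$. Therefore
\[
\int_{\R^n}\prod_{j=1}^m|\mathcal E_jf_j|^{\frac2{m-1}}\,dx\le\sum_{x\in\Z^n}\prod_{j=1}^ma_j(x)^{\frac1{m-1}}\ls\prod_{j=1}^m\|f_j\|_{L^2(\Sigma_j)}^{\frac2{m-1}},
\]
which is \eqref{eq:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bej} I. Bejenaru, \emph{The multilinear restriction estimate: a short proof and a refinement}, Math. Res. Lett. \textbf{24} (2017).

\bibitem{BH} I. Bejenaru and S. Herr, \emph{Convolutions of singular measures and applications to the Zakharov system}, J. Funct. Anal. \textbf{261} (2011).

\bibitem{BHT} I. Bejenaru, S. Herr and D. Tataru, \emph{A convolution estimate for two-dimensional hypersurfaces}, Rev. Mat. Iberoam. \textbf{26} (2010).

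\bibitem{Ben} J. Bennett, \emph{Aspects of multilinear harmonic analysis related to transversality}, Contemp. Math. \textbf{612}, Amer. Math. Soc., 2014, 1--28.

\bibitem{BB} J. Bennett and N. Bez, \emph{Some nonlinear Brascamp-Lieb inequalities and applications to harmonic analysis}, J. Funct. Anal. \textbf{259} (2010).

\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ and T. Tao, \emph{The Brascamp-Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. \textbf{17} (2008).

\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. \textbf{196} (2006), 261--302.

\bibitem{BCW} J. Bennett, A. Carbery and J. Wright, \emph{A non-linear generalisation of the Loomis-Whitney inequality and applications}, Math. Res. Lett. \textbf{12} (2005).

\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations. I. Monge-Amp\`ere equation}, Comm. Pure Appl. Math. \textbf{37} (1984), 369--402.

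\bibitem{Cairo} H. Cairo, \emph{A counterexample to the Mizohata-Takeuchi conjecture}, arXiv:2502.06137.

\bibitem{CHV} A. Carbery, T. S. H\"anninen and S. I. Valdimarsson, \emph{Disentanglement, multilinear duality and factorisation for nonpositive operators}, Anal. PDE \textbf{16} (2023).

\bibitem{CV} A. Carbery and S. I. Valdimarsson, \emph{The endpoint multilinear Kakeya theorem via the Borsuk-Ulam theorem}, J. Funct. Anal. \textbf{264} (2013), 1643--1663.

\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{Guth} L. Guth, \emph{The endpoint case of the Bennett-Carbery-Tao multilinear Kakeya conjecture}, Acta Math. \textbf{205} (2010), 263--286.

\bibitem{Guth2} L. Guth, \emph{A short proof of the multilinear Kakeya inequality}, arXiv:1409.4683.

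\bibitem{KS} H. Koch and S. Steinerberger, \emph{Convolution estimates for singular measures and some global nonlinear Brascamp-Lieb inequalities}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{145} (2015).

\bibitem{Serre} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018).

\bibitem{Tao} T. Tao, \emph{Sharp bounds for multilinear curved Kakeya, restriction and oscillatory integral estimates away from the endpoint}, arXiv:1907.11342.

\end{thebibliography}

\end{document}
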